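\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{On the fractal uncertainty principle for dilated Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42A38 (primary) 28A80, 11B30, 81Q50 (secondary)}
\keywords{Fractal uncertainty principle, Cantor sets, inverse theorems, open quantum maps}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}

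\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{ex}[equation]{Example}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\begin{abstract}
Let $\calC_k$ be the set of integers in $[0,N)$, $N = M^k$, whose digits in base $M$ lie in a fixed alphabet of size $M^{\delta}$. We prove that
\[ \big\| N^{-1/2}\big(e^{-2\pi i \alpha xy/N}\big)_{x,y \in \calC_k} \big\| = N^{-(1-\delta)/2 + o(1)} \]
for every irrational $\alpha$. This settles a conjecture of Dyatlov, with the best possible exponent. We also find the sharp uncertainty exponent for a pair of $\times a$ and $\times b$ invariant sets, and obtain a spectral gap of Jakobson--Naud size for open quantum baker's maps, for a density one set of matrix sizes.
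\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the uncertainty principle for Cantor sets defined by restricting digits. For a base $M \geq 2$ and a non-empty alphabet $A \subset \{0,\ldots,M-1\}$, write
\[ \calC_k(M,A) := \Big\{ \sum_{j=0}^{k-1} d_j M^j : d_j \in A \Big\} \quad \text{and} \quad \delta_A := \frac{\log |A|}{\log M}. \]
Let $N = M^k$ and $e(t) := e^{2\pi i t}$. Given two alphabets $A,B$ and a \emph{dilation} $\alpha \in \R$, let $r_k(\alpha)$ be the operator norm of the matrix
\[ N^{-1/2} \big( e(-\alpha xy/N) \big)_{x \in \calC_k(M,A),\, y \in \calC_k(M,B)}. \]
For $\alpha = 1$ this is a submatrix of the unitary discrete Fourier transform. The main result determines the decay rate of $r_k(\alpha)$ for every irrational $\alpha$:

\begin{thm}\label{main} Let $\alpha \in \R \setminus \Q$ and $\beta := \tfrac12(1 - \max\{\delta_A,\delta_B\})$. For every $\epsilon > 0$ there are a constant $C$ and an open interval $J \ni \alpha$ such that
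\[ N^{-\beta} \leq r_k(\alpha') \leq C N^{-\beta + \epsilon}, \qquad k \geq 0, \ \alpha' \in J. \]
\end{thm}

The lower bound is the length of a single row or column, so the theorem says that the matrix exhibits square root cancellation. To describe what was known, take $A = B$ and $\delta := \delta_A \in (0,1)$. A bound $r_k(\alpha) = O(N^{-\beta})$ is called a \emph{fractal uncertainty principle} with exponent $\beta$, a notion due to Dyatlov and Zahl \cite{DZ}. The exponent $\max\{0,\tfrac12 - \delta\}$ is trivial. Dyatlov and Jin \cite{DJ1} improved on it for $\alpha = 1$. For other $\alpha \neq 0$, an improvement follows from the theorems of Bourgain--Dyatlov \cite{BD2} and Dyatlov--Jin \cite{DJ2} on Ahlfors-regular sets. All these gains depend on the regularity constant, hence on $M$. For $\alpha = 1$ they have to, as was observed in \cite{DJ1}.

\begin{ex}\label{ex} Let $M = 4L^2$ and $A = B = \{0,\ldots,L-1\}$. For $x \in \calC_k(M,A)$ and $0 \leq j < k$, the fractional part of $xM^{j-k}$ is at most $L/M$. Hence
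\[ \Big| \sum_{y \in \calC_k(M,A)} e(xy/N) \Big| = \prod_{j=0}^{k-1} \Big| \sum_{d=0}^{L-1} e(dxM^{j-k}) \Big| \geq (L/\sqrt2)^k. \]
Testing on a constant vector gives $r_k(1) \geq 8^{-k/2}$. As $L \to \infty$, the dimension tends to $\tfrac12$ and the best exponent at $\alpha = 1$ tends to $0$. By Theorem \ref{main}, the best exponent at any irrational $\alpha$ tends to $\tfrac14$. \end{ex}

Dyatlov \cite[Section 4]{Dy} conjectured that a generic dilation removes this defect:

\begin{conjecture}[Dyatlov]\label{conj} For $\delta \in (0,1)$ there is $\beta > \max\{0,\tfrac12 - \delta\}$, depending only on $\delta$, such that for every Cantor set of dimension $\delta$ as above, $r_k(\alpha) = O(N^{-\beta})$ for generic $\alpha \in [1,M]$. \end{conjecture}

Theorem \ref{main} proves the conjecture with any $\beta < (1-\delta)/2$, and shows that ``generic'' can be read as ``irrational''. No larger exponent is possible, and Example \ref{ex} shows that rational dilations cannot all be included.

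Exponents depending only on the dimension have previously come from randomness or from non-linearity. Eswarathasan and Han \cite{EH} obtained any exponent below $\tfrac12 - \tfrac34\delta$ for most alphabets in a large base, when $\alpha = 1$ and $\delta < \tfrac23$. This is as far as a fourth moment can go, since the Schatten $4$-norm of the matrix is always at least $N^{3\delta/4 - 1/2}$. For hyperbolic surfaces, Bourgain and Dyatlov \cite{BD1} used the sum-product phenomenon to improve the exponent $\tfrac12 - \delta$ by an amount depending only on $\delta$. Cohen and Dyatlov \cite{CD} recently found an explicit improvement for $\delta$ near $\tfrac12$. Both results exploit a non-linearity which is absent here. The value $(1-\delta)/2$ was known for certain special alphabets at $\alpha = 1$, see \cite{DJ1}.

If the two bases are multiplicatively independent, there are no exceptional dilations at all. Let $\calF_h f(\xi) := (2\pi h)^{-1/2}\int e^{-ix\xi/h}f(x)\,dx$, and let $X(h)$ be the $h$-neighbourhood of $X$ in $\R$.

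\begin{thm}\label{timesAB} Let $a,b \geq 2$ be integers with $\log a/\log b \notin \Q$. Let $X,Y \subset [0,1) \cong \R/\Z$ be non-empty closed sets, invariant under multiplication by $a$ and $b$ respectively. Then, as $h \to 0$,
\[ \|\one_{X(h)} \calF_h \one_{Y(h)}\|_{L^2(\R) \to L^2(\R)} = h^{\frac12(1 - \max\{\Hd X,\Hd Y\}) + o(1)}. \]
\end{thm}

This is a counterpart, for the Fourier transform, of the theorems of Shmerkin \cite{Sh} and Wu \cite{Wu} on Furstenberg's intersection conjecture.

One reason for studying $r_k(\alpha)$ is that it controls the spectra of open quantum baker's maps \cite{DJ1,DJ2}. Fix $M$, $A$ and $\chi \in C_c^{\infty}((0,1);[0,1])$. Let $F_N = N^{-1/2}(e(-jl/N))_{0 \leq j,l < N}$, and let $\chi_N$ be the diagonal matrix with entries $\chi(j/N)$. For $N$ divisible by $M$, the \emph{open quantum baker's map} is
\[ U_N := F_N^{\ast} \bigoplus_{d=0}^{M-1} \one_A(d)\, \chi_{N/M}F_{N/M}\chi_{N/M}. \]
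Let $k(N)$ be the integer with $M^{k(N)} \leq N < M^{k(N)+1}$.

\begin{thm}\label{baker} Let $N \to \infty$ along a sequence of multiples of $M$ on which $N/M^{k(N)}$ converges to an irrational number. Then the spectral radius of $U_N$ is at most $\sqrt{|A|/M} + o(1)$. In particular, for every $\epsilon > 0$, the set of those $N$ for which it exceeds $\sqrt{|A|/M} + \epsilon$ has density zero. \end{thm}

The number $\sqrt{|A|/M} = M^{-(1-\delta_A)/2}$ corresponds, in this model, to the spectral gap conjectured by Jakobson and Naud \cite{JN} for hyperbolic surfaces.

The proofs give no rate for the $o(1)$ terms. They also leave open the following:

\begin{question} Fix $M,A,B$, and let $\beta' < \beta$. Is $r_k(\alpha) = O(N^{-\beta'})$ for all but finitely many $\alpha \in [1,M]$? \end{question}

\subsection{Proof outline}\label{s:outline}

The strategy comes from Orponen's paper \cite{Or} on sums of Ahlfors-regular sets, where a gain depending on the regularity constant is upgraded to one which does not. Orponen works with a class of sets closed under magnification, and considers the worst exponent in the class. A nearly worst example at a small scale is cut at the square root of that scale. This reveals a product structure, to which Shmerkin's inverse theorem applies. The inverse theorem gives full branching on a definite fraction of scales, while the other scales are no worse than the class permits. Adding up the two kinds of scales beats the worst exponent. Our argument is also close to Shmerkin's proof of his theorem on $L^q$ dimensions \cite{Sh}, which builds on Hochman's work \cite{Ho}. The way in which irrationality is used, and the passage to two bases, are taken from there.

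Those arguments count points, whereas $r_k(\alpha)$ depends on cancellation. The new step is to extract an additive structure from an oscillatory matrix. We measure the matrix in a Schatten norm of large finite order. As in the fast Fourier transform, the matrix at scale $N^2$ essentially factors as
\[ (T \otimes 1)\, W\, (1 \otimes T'), \]
where $T,T'$ are matrices of the same type at scale $N$, and $W$ is diagonal with entries $e(\alpha xy)$. This makes the Schatten norms submultiplicative, so their excess over the expected value grows with some exponent $\kappa \geq 0$. We need to show that $\kappa = 0$.

Suppose that $\kappa > 0$. Submultiplicativity is then nearly an equality, and this forces two orthogonal projections to nearly commute. They are built from the dominant singular subspaces of $T$ and $T'$. Computing a trace, we find that the subspace of $T'$ is nearly invariant under multiplication by $y \mapsto e(\alpha t y)$ for about $N^{\kappa}$ integers $t$. For this step it matters that the Schatten norm sees the whole subspace, and not just one singular vector.

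Multiplication by $e(sy)$ corresponds to translating the first Cantor set by $s$. For irrational $\alpha$ and suitable $N$, the translations $\alpha t$ are well separated modulo $1$. The set of all such approximate symmetries is nearly closed under subtraction, so by the inverse theorem it contains a subset with nearly full branching on a fraction $\kappa/2$ of the scales. Now average the Cantor measure over this subset. By near invariance, the Schatten norm hardly decreases. On the other hand, at each scale of full branching the averaged measure resembles Lebesgue measure, and has no excess by Plancherel's theorem. The other scales contribute at most $\kappa$ each. So the excess drops to about $\kappa - \kappa^2/2$, a contradiction.

\subsection{Notation} Logarithms are in base $2$. For an operator $T$, the operator norm is $\|T\|$, and $\|T\|_p := (\tr (T^{\ast}T)^{p/2})^{1/p}$ is the Schatten norm. We write $f \lesssim g$ if $f \leq Cg$, and $f \sim g$ if $f \lesssim g \lesssim f$. The constant may depend on the bases, on the Schatten exponent and on an upper bound for the dilations considered. Other dependencies are shown by subscripts.

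\section{Some definitions}

Fix bases $a,b \geq 2$, non-empty alphabets $A \subset \{0,\ldots,a-1\}$ and $B \subset \{0,\ldots,b-1\}$, and an exponent $2 \leq p < \infty$. Write
\[ X_l := \calC_l(a,A), \quad Y_k := \calC_k(b,B), \quad \delta_A := \frac{\log|A|}{\log a}, \quad \delta_B := \frac{\log|B|}{\log b}. \]

\begin{definition}[Gram matrices] For $z \in \R$, let $\ee_k(z) := (e(zy))_{y \in Y_k} \in \ell^2(Y_k)$. For a finite measure $\rho$ on $\R$, put
\[ G_k(\rho) := \int \ee_k(z)\ee_k(z)^{\ast}\, d\rho(z) \quad \text{and} \quad \Phi_k(\rho) := |Y_k|^{-1/p}\|G_k(\rho)\|_p. \]
Let $D_s$ be the unitary operator of multiplication by $y \mapsto e(sy)$ on $\ell^2(Y_k)$. \end{definition}

The matrix $G_k(\rho)$ is positive semidefinite and linear in $\rho$, so $\Phi_k$ is monotone and convex. Translating $\rho$ by $s$ replaces $G_k(\rho)$ by $D_sG_k(\rho)D_s^{\ast}$. If $\rho,\rho'$ are probability measures, then $\tr G_k(\rho) = |Y_k|$, and we obtain
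\begin{equation}\label{basic} 1 \leq \Phi_k(\rho) \leq |Y_k| \quad \text{and} \quad \Phi_k(\rho \ast \rho') \leq \min\{\Phi_k(\rho),\Phi_k(\rho')\}. \end{equation}

The first lemma allows us to discard bounded phases.

\begin{lemma}\label{phases} Let $f,g$ be real functions with $\|f\|_{\infty}\|g\|_{\infty} \leq L$. Multiplying the kernel of an integral operator by $e(f(\omega)g(\omega'))$ changes its operator norm, and each Schatten norm, by a factor between $e^{-2\pi L}$ and $e^{2\pi L}$. \end{lemma}

\begin{proof} Expand the exponential as a power series. The $j$th term composes the operator with multiplication by $f^j$ and by $g^j$, and has coefficient $(2\pi i)^j/j!$. This gives the upper bound. For the lower bound, replace $f$ by $-f$. \end{proof}

\begin{definition}[Decompositions] A \emph{$(k,L)$-decomposition} of a probability measure $\rho$ is a finite convex combination $\rho = \sum_i w_i\tilde\rho_i$, where $\tilde\rho_i$ is the image of a probability measure $\rho_i$ on $[0,L]$ under a map $u \mapsto z_i + b^{-k}u$. We call the measures $\rho_i$ the \emph{pieces}, and write $\rho^{\circ}$ for the measure which puts mass $w_i$ at $z_i$. The points $z_i$ need not be separated, or even distinct. \end{definition}

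\begin{lemma}\label{split} For every $(k,L)$-decomposition of $\rho$, and every $j \geq 0$,
\begin{equation}\label{tensor} \|G_{k+j}(\rho)\|_p \sim_L \Big\| \sum_i w_i\, \ee_k(z_i)\ee_k(z_i)^{\ast} \otimes D_{b^kz_i}G_j(\rho_i)D_{b^kz_i}^{\ast} \Big\|_p. \end{equation}
Moreover,
\begin{equation}\label{sub} \Phi_k(\rho) \sim_L \Phi_k(\rho^{\circ}) \quad \text{and} \quad \Phi_{k+j}(\rho) \lesssim_L \Phi_k(\rho) \cdot \max_i \Phi_j(\rho_i). \end{equation}
\end{lemma}

\begin{proof} Give the set of pairs $(i,u)$ the measure $w_i\,d\rho_i(u)$. Then $G_{k+j}(\rho) = VV^{\ast}$, where $V$ has kernel $e((z_i + b^{-k}u)y)$, $y \in Y_{k+j}$. Write $y = y_1 + b^ky_2$ with $y_1 \in Y_k$ and $y_2 \in Y_j$. The kernel becomes
\[ e(z_iy_1) \cdot e(b^kz_iy_2) \cdot e(uy_2) \cdot e(u \cdot b^{-k}y_1). \]
By Lemma \ref{phases}, deleting the last factor changes $\|V\|_{2p}^2 = \|VV^{\ast}\|_p$ by a bounded factor. After the deletion, $VV^{\ast}$ is the operator on the right of \eqref{tensor}. This proves \eqref{tensor}, and the case $j = 0$ is the first part of \eqref{sub}.

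Let $T$ be the matrix with columns $w_i^{1/2}\ee_k(z_i)$, let $H := T^{\ast}T$, and let
\[ \mathbf{G} := \bigoplus_i D_{b^kz_i}G_j(\rho_i)D_{b^kz_i}^{\ast}. \]
The operator in \eqref{tensor} is $(T \otimes 1)\mathbf{G}(T^{\ast} \otimes 1)$. It has the same non-zero eigenvalues as $\mathbf{G}^{1/2}(H \otimes 1)\mathbf{G}^{1/2}$. The Araki--Lieb--Thirring inequality \cite{Ar} states that $\tr (Q^{1/2}PQ^{1/2})^p \leq \tr (P^pQ^p)$ for positive semidefinite matrices $P,Q$ and $p \geq 1$. So the $p$th power of the right side of \eqref{tensor} is at most
\[ \sum_i H^p(i,i)\, \|G_j(\rho_i)\|_p^p \leq \|H\|_p^p \cdot \max_i \|G_j(\rho_i)\|_p^p. \]
Since $TT^{\ast} = G_k(\rho^{\circ})$ and $|Y_{k+j}| = |Y_k||Y_j|$, the second part of \eqref{sub} follows from the first. \end{proof}

\begin{lemma}\label{flat} Let $\rho$ be a probability measure on $[0,1]$ which gives mass at most $\Lambda b^{-k}$ to each interval of length $b^{-k}$. Then $\Phi_k(\rho) \lesssim \Lambda$. \end{lemma}

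\begin{proof} Decompose $\rho$ along the $b$-adic intervals of length $b^{-k}$. Modulo $1$, the measure $\rho^{\circ}$ is at most $2\Lambda$ times the uniform probability measure on $b^{-k}\Z/\Z$. The Gram matrix of the latter is the identity. Now apply \eqref{sub}. \end{proof}

\begin{definition}[Cantor measures] For $\alpha > 0$, let $\mu_{\alpha}$ be the law of $\alpha\sum_{j \geq 1}d_ja^{-j}$, where the digits $d_j$ are independent and uniformly distributed in $A$. \end{definition}

Conditioning on the first $l$ digits gives a $(k,L)$-decomposition of $\mu_{\alpha}$ with
\begin{equation}\label{selfsim} w_x = |X_l|^{-1}, \qquad z_x = \alpha xa^{-l}, \qquad \rho_x = \mu_{\alpha b^ka^{-l}}, \qquad x \in X_l, \end{equation}
and $L = \alpha b^ka^{-l}$.

\begin{definition}[Uniform sets] A non-empty finite set $V \subset \R$ is \emph{$(m,n)$-uniform}, with \emph{branching numbers} $R_0,\ldots,R_{n-1}$, if the following holds. Each dyadic interval of length $2^{-mn}$ contains at most one point of $V$. For $0 \leq s < n$, each dyadic interval of length $2^{-ms}$ meeting $V$ contains exactly $R_s$ dyadic intervals of length $2^{-m(s+1)}$ meeting $V$. For $\epsilon > 0$ we write
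\[ \calS_{\epsilon}(V) := \{0 \leq s < n : R_s \geq 2^{(1-\epsilon)m}\}. \]
\end{definition}

\section{Technical version of the main theorem}

All three theorems in the introduction will follow from one estimate for Gram matrices.

\begin{thm}\label{mainTec} Assume that $\delta_A \geq \delta_B$. Let $2 \leq p < \infty$ and $\epsilon > 0$.
\begin{itemize}
\item[(I)] If $a = b$ and $\alpha_0 > 0$ is irrational, then there are $C$ and an open interval $J \ni \alpha_0$ such that $\Phi_k(\mu_{\alpha}) \leq Cb^{\epsilon k}$ for all $k \geq 0$ and $\alpha \in J$.
\item[(II)] If $\log a/\log b \notin \Q$, then there is $C$ such that $\Phi_k(\mu_{\alpha}) \leq Cb^{\epsilon k}$ for all $k \geq 0$ and $\alpha \geq 1$.
\end{itemize}
\end{thm}

We use the theorem in the following form. Suppose that $\alpha \lesssim 1$ and $a^l \sim b^k$. The Gram matrix of the columns of $(e(-\alpha xa^{-l}y))_{x \in X_l, y \in Y_k}$ is $|X_l| \cdot G_k(\mu_{\alpha}^{\circ})$, where $\mu_{\alpha}^{\circ}$ comes from \eqref{selfsim}. Therefore \eqref{sub} gives
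\begin{equation}\label{toMatrix} \big\|(e(-\alpha xa^{-l}y))_{x \in X_l,\, y \in Y_k}\big\|^2 \lesssim |X_l| \cdot b^{k/p}\,\Phi_k(\mu_{\alpha}). \end{equation}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{mainTec}] After complex conjugation and transposition, we may assume that $\alpha > 0$ and $\delta_A \geq \delta_B$. Take $a = b = M$, $l = k$ and $p \geq 1/\epsilon$. By \eqref{toMatrix} and (I), we have $r_k(\alpha')^2 \leq CN^{\delta_A - 1 + 2\epsilon}$ for $\alpha'$ near $\alpha$. Each column of the matrix has length $N^{(\delta_A - 1)/2}$, which gives the lower bound. \end{proof}

\begin{proof}[Proof of Theorem \ref{timesAB}, assuming Theorem \ref{mainTec}] The box dimensions of $X,Y$ exist and equal their Hausdorff dimensions \cite{Fu}. Let $f$ be the indicator function of an interval of length $h$ inside $Y(h)$. Then $|\calF_hf| \gtrsim \|f\|_2$ on $[-1,2]$, so the norm is at least $h^{(1 - \Hd X)/2 + o(1)}$. The same holds with $Y$ in place of $X$, by symmetry.

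For the upper bound, fix $\epsilon > 0$ and a large integer $q$. By invariance, all base $a^q$ digits of the points of $X$ lie in the alphabet $A := \{\lfloor a^qx \rfloor : x \in X\}$, and $|A| \leq a^{q(\Hd X + \epsilon)}$. Define $B$ similarly, and rename the bases $a^q,b^q$ as $a,b$. By symmetry we may assume that $\delta_A \geq \delta_B$. Choose $k,l$ so that $\alpha := (2\pi hb^k)^{-1} \in [1,b)$ and $a^l \sim b^k$. Then $X(h)$ and $Y(h)$ are covered by the points
\[ xa^{-l} + ub^{-k} \quad \text{and} \quad (y + w)b^{-k}, \qquad x \in X_l, \ y \in Y_k, \ |u|,|w| \lesssim 1. \]
In these coordinates the oscillatory factor in the kernel of $\calF_h$ is
\[ e(-\alpha xa^{-l}y) \cdot e(-\alpha xa^{-l}w) \cdot e(-\alpha ub^{-k}(y + w)). \]
Lemma \ref{phases} removes the last two factors. So the square of the norm is $\lesssim h^{-1} \cdot h^2$ times the left side of \eqref{toMatrix}. By (II) with $p \geq 1/\epsilon$, this is $\lesssim_{\epsilon} h^{1 - \delta_A - 2\epsilon}$. \end{proof}

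\begin{proof}[Proof of Theorem \ref{baker}, assuming Theorem \ref{main}] The reduction is due to Dyatlov and Jin \cite{DJ1,DJ2}. We repeat it, since we need it along a sequence. Write $k = k(N)$, $\alpha = N/M^k$ and $\calC_k = \calC_k(M,A)$, and fix a small $\epsilon > 0$. Constants may depend on $\chi$ and $\epsilon$. For $l = dN/M + l'$ with $0 \leq l' < N/M$,
\[ U_N(j,l) = \one_A(d)\frac{\sqrt M}{N}\, e\Big(\frac{jd}{M}\Big)\chi\Big(\frac{Ml'}{N}\Big) \sum_{t \in \Z} \chi\Big(\frac{Mt}{N}\Big) e\Big(\frac{t(j - Ml')}{N}\Big). \]
By Poisson summation, the last sum is $O(N^{-\infty})$ unless $\dist(j - Ml',N\Z) \leq N^{\epsilon}$. As $\chi$ vanishes near $0$ and $1$, the entry is $O(N^{-\infty})$ unless $d \in A$ and $|j - Ml'| \leq N^{\epsilon}$. In that case $l/N$ is within $N^{\epsilon - 1}$ of $(d + j/N)/M$. Iterating $k$ times and using $\|U_N\| \leq 1$, we get
\begin{equation}\label{propagation} U_N^k = U_N^k\one_Z + O(N^{-\infty}), \qquad Z := \{0 \leq l < N : \dist(l,\alpha\calC_k) \leq N^{2\epsilon}\}. \end{equation}
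The matrix $F_N$ and the direct sum in the definition of $U_N$ are symmetric, so $F_NU_NF_N^{\ast}$ is the transpose of $U_N$. Hence the transpose of \eqref{propagation} gives $F_NU_N^k = \one_ZF_NU_N^k + O(N^{-\infty})$.

Let $U_N\psi = \lambda\psi$ with $\|\psi\| = 1$ and $|\lambda| \geq 1/M$. Then $F_N\psi = \one_ZF_N\psi + O(N^{-\infty})$, and so
\[ |\lambda|^k \leq \|\one_Z\psi\| + O(N^{-\infty}) \leq \|\one_ZF_N\one_Z\| + O(N^{-\infty}). \]
The set $Z$ is covered by $O(N^{2\epsilon})$ integer translates of $\{\lfloor \alpha x \rfloor : x \in \calC_k\}$. Translating the rows or columns of a submatrix of $F_N$ does not change its norm. Also,
\[ \frac{\lfloor \alpha x \rfloor \lfloor \alpha y \rfloor}{N} = \frac{\alpha xy}{M^k} - \frac{x}{M^k}\{\alpha y\} - \{\alpha x\}\frac{y}{M^k} + \frac{\{\alpha x\}\{\alpha y\}}{N}. \]
Lemma \ref{phases} now shows that $\|\one_ZF_N\one_Z\| \lesssim N^{4\epsilon}r_k(\alpha)$, where $B = A$. Along the sequence, $\alpha$ eventually lies in the interval $J$ given by Theorem \ref{main} at the limit point. Thus $|\lambda|^k \lesssim N^{-(1 - \delta_A)/2 + 5\epsilon}$. Take $k$th roots, and let $\epsilon \to 0$.

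Finally, consider those $N$ for which the spectral radius exceeds $\sqrt{|A|/M} + \epsilon$. The limit points of $N/M^{k(N)}$ along this set form a compact subset of $\Q$. They can be covered by finitely many open intervals of arbitrarily small total length, so the set has density zero. \end{proof}

\subsection{Proof of Theorem \ref{mainTec}}\label{s:reduction}

We first choose a class of Cantor measures which is closed under magnification. In case (I), let $\calO := \{\alpha_0\}$ and $\calR\alpha_0 := \alpha_0$. In case (II), let $\calO := [1,a)$, and let $\calR\alpha$ be the unique element of $\calO$ of the form $\alpha ba^{-l}$, $l \in \Z$. In the coordinate $\log_a\alpha$, the map $\calR$ is an irrational rotation. In both cases
\begin{equation}\label{rotation} \calR^k\alpha = \alpha b^ka^{-l} \quad \text{for some } l = l(\alpha,k) \geq 0 \text{ with } a^l \sim b^k. \end{equation}
By \eqref{selfsim} and \eqref{sub}, there is a constant $C_0 \geq 1$ such that
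\begin{equation}\label{cocycle} \Phi_{k+j}(\mu_{\alpha}) \leq C_0\,\Phi_k(\mu_{\alpha})\,\Phi_j(\mu_{\calR^k\alpha}), \qquad \alpha \in \calO. \end{equation}
Fekete's lemma and \eqref{basic} yield a number $\kappa \in [0,1]$ with
\begin{equation}\label{kappa} \Psi_k := \sup_{\alpha \in \calO}\Phi_k(\mu_{\alpha}) = b^{\kappa k + o(k)}. \end{equation}
The next proposition says that if $\kappa > 0$, then \eqref{cocycle} loses a power at suitable scales.

\begin{proposition}\label{mainProp} Assume that $\delta_A \geq \delta_B$ and $\kappa > 0$, and let $c > 0$. There is $\zeta > 0$ such that the following holds for all large $K$. Let $N := b^K$ and $\alpha \in \calO$, and assume that $\alpha' := \calR^K\alpha$ satisfies
\begin{equation}\label{separation} \dist(\alpha't,\Z) \geq c/N \quad \text{for all integers } 0 < t < a^{l(\alpha,K)}. \end{equation}
Then $\Phi_{2K}(\mu_{\alpha}) \leq N^{2\kappa - \zeta}$. \end{proposition}

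\begin{proof}[Proof of Theorem \ref{mainTec}, assuming Proposition \ref{mainProp}] We claim that $\kappa = 0$. By the proposition, it is enough to find $c > 0$, a sequence $K \to \infty$, and dilations $\alpha = \alpha_K \in \calO$ which satisfy \eqref{separation} and
\begin{equation}\label{counter} \Phi_{2K}(\mu_{\alpha}) \geq N^{2\kappa - o(1)}. \end{equation}

In case (I), \eqref{counter} is part of \eqref{kappa}, and $a^{l(\alpha,K)} = N$. Let $q$ be a large denominator of a continued fraction convergent of $\alpha_0$. Then $\dist(\alpha_0t,\Z) \geq 1/(2q)$ for $0 < t < q$. Choosing $K$ with $N \leq q < bN$ gives \eqref{separation} with $c = 1/(2b)$.

In case (II), give $\calO$ the $\calR$-invariant probability measure proportional to $d\alpha/\alpha$. The function $f_k(\alpha) := \log_b\Phi_k(\mu_{\alpha})$ is continuous on $[1,a]$, and \eqref{cocycle} gives
\[ f_{nk}(\alpha) \leq \sum_{i=0}^{n-1}f_k(\calR^{ik}\alpha) + n\log_bC_0. \]
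The orbits of the irrational rotation $\calR^k$ equidistribute uniformly. Letting $n \to \infty$, we obtain $\int f_k \geq \kappa k - \log_bC_0$. Since $f_k \leq \kappa k + o(k)$ everywhere, \eqref{counter} holds outside a set of dilations of measure $o(1)$. For each integer $t > 0$, the set of $\alpha' \in \calO$ with $\dist(\alpha't,\Z) < c/N$ has measure $\lesssim c/N$. Only values $t \lesssim N$ occur in \eqref{separation}, so \eqref{separation} fails on a set of measure $\lesssim c$. For small $c$ and all large $K$, some $\alpha$ satisfies both conditions. This proves the claim.

Statement (II) follows for $\alpha \in [1,a)$. For larger $\alpha$, \eqref{selfsim} with $k = 0$ shows that $\mu_{\alpha}$ is an average of translates of a measure $\mu_{\alpha'}$ with $\alpha' \in [1,a)$, so we may use convexity.

For (I), note that when $a = b$, the inequality $\Phi_{k+j}(\mu_{\alpha}) \leq C_0\Phi_k(\mu_{\alpha})\Phi_j(\mu_{\alpha})$ holds for all $0 < \alpha \leq \alpha_0 + 1$ with a single constant $C_0$. Since $\kappa = 0$, there is $k_0 \geq 1$ with $C_0\Phi_{k_0}(\mu_{\alpha_0}) < b^{\epsilon k_0}$. By continuity, the same holds for all $\alpha$ in an open interval $J \ni \alpha_0$. Iterating gives (I). \end{proof}

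\section{Proof of Proposition \ref{mainProp}}

The proof uses the following estimate, which is established in Section \ref{s:flattening}. It says that averaging over a uniform set removes the excess $\kappa$ at each scale of nearly full branching.

\begin{proposition}\label{flattening} Let $0 < \epsilon < \kappa$. There is $m_0$ such that the following holds for $m \geq m_0$. Let $K \geq 1$ and $n := \lfloor m^{-1}\log b^K \rfloor$, and let $\nu$ be the uniform probability measure on an $(m,n)$-uniform set $V$. Then
\[ \Phi_K(\mu_{\alpha} \ast \nu) \lesssim_m 2^{(\kappa + \epsilon)mn - (\kappa - \epsilon)m|\calS_{\epsilon}(V)|}, \qquad \alpha \in \calO. \]
\end{proposition}

\subsection{Statement of Shmerkin's inverse theorem}

We need the following part of \cite[Theorem 2.1]{Sh}, in the case $q = 2$. For a finitely supported measure $\eta$, write $\|\eta\|_{\ell^2}^2 := \sum_z\eta(\{z\})^2$.

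\begin{thm}[Shmerkin]\label{shmerkin} For every $\epsilon > 0$ and $m_0$, there are $\vartheta > 0$ and $m \geq m_0$ with the following property. Let $n$ be large, let $\Delta := 2^{-mn}$, and let $\eta_1,\eta_2$ be probability measures on $\Delta\Z \cap [0,1)$ such that
\[ \|\eta_1 \ast \eta_2\|_{\ell^2} \geq \Delta^{\vartheta}\|\eta_1\|_{\ell^2}. \]
Then there are $U \subset \spt\eta_1$ and $z_0 \in \Delta\Z$ such that $U + z_0$ is $(m,n)$-uniform and
\[ m|\calS_{\epsilon}(U + z_0)| \geq \log\|\eta_2\|_{\ell^2}^{-2} - \epsilon mn. \]
\end{thm}

\subsection{Choosing constants, and the counter assumption}

Set $\epsilon := \kappa^2/8$. Let $m_0$ be given by Proposition \ref{flattening}, and then let $\vartheta$ and $m$ be given by Theorem \ref{shmerkin}. These numbers stay fixed.

If Proposition \ref{mainProp} is false, there are a sequence $K \to \infty$ and dilations $\alpha = \alpha_K \in \calO$ satisfying both \eqref{separation} and \eqref{counter}. All $o(1)$ terms below refer to this sequence. We write $N = b^K$, $\alpha' = \calR^K\alpha$ and $l = l(\alpha,K)$.

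\subsection{Deriving a product structure}

Let $T \colon \ell^2(X_l) \to \ell^2(Y_K)$ have columns $|X_l|^{-1/2}\ee_K(\alpha xa^{-l})$, and put
\[ H := T^{\ast}T, \qquad G := G_K(\mu_{\alpha'}), \qquad W := \bigoplus_{x \in X_l}D_{\alpha'x}. \]
Thus $W$ is a unitary operator on $\ell^2(X_l) \otimes \ell^2(Y_K)$. Apply \eqref{tensor} with $k = j = K$ to the decomposition \eqref{selfsim}. Since $b^Kz_x = \alpha'x$, the result is
\begin{equation}\label{product} \begin{split} \|G_{2K}(\mu_{\alpha})\|_p &\sim \|(T \otimes 1)W(1 \otimes G)W^{\ast}(T^{\ast} \otimes 1)\|_p \\ &= \|(H^{1/2} \otimes 1)W(1 \otimes G^{1/2})\|_{2p}^2. \end{split} \end{equation}
Both $H$ and $G$ have trace $|Y_K| \leq N$ and rank at most $|Y_K|$. By \eqref{sub} and \eqref{kappa},
\begin{equation}\label{upper} \max\{\|H\|_p^p, \|G\|_p^p\} \leq |Y_K|N^{p\kappa + o(1)}. \end{equation}
The assumption $\delta_A \geq \delta_B$ is used only through the bound
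\begin{equation}\label{diagonal} H(x,x) = |Y_K|/|X_l| \lesssim 1, \qquad x \in X_l. \end{equation}

Split the spectra of $H$ and $G$ into dyadic ranges. Eigenvalues below $N^{-10}$ contribute $o(1)$ to the last norm in \eqref{product}, because the space has dimension $\lesssim N^2$. This is negligible, as the left side of \eqref{product} is at least $1$. There remain $O(K)$ ranges for each operator. By the triangle inequality, there are $\lambda,\lambda' > 0$ such that the spectral projection $\Pi$ of $H$ for $[\lambda,2\lambda)$, and the spectral projection $\Pi'$ of $G$ for $[\lambda',2\lambda')$, satisfy
\begin{equation}\label{pigeon} \|G_{2K}(\mu_{\alpha})\|_p \lesssim K^4\lambda\lambda'\|S\|_{2p}^2, \qquad S := (\Pi \otimes 1)W(1 \otimes \Pi'). \end{equation}
Let $v,v' \geq 1$ be the ranks of $\Pi,\Pi'$.

\subsection{From operators to translations}

The following function measures how nearly $D_s$ preserves the range of $\Pi'$:
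\begin{equation}\label{phi} \varphi(s) := \frac{1}{v'}\tr(\Pi'D_s\Pi'D_s^{\ast}) = \sum_{y,y' \in Y_K}\frac{|\Pi'(y,y')|^2}{v'}\,e(s(y - y')). \end{equation}
The first formula shows that $0 \leq \varphi \leq 1$. The second shows that $\varphi$ is even and $1$-periodic, and that its Fourier coefficients form a probability vector.

\begin{lemma}\label{symmetries} We have
\begin{equation}\label{dominant} \lambda'(v')^{1/p} \geq |Y_K|^{1/p}N^{\kappa - o(1)}. \end{equation}
Moreover, there is $\gamma \in (0,1]$ with $\gamma \geq N^{-o(1)}$ such that $\{s \in [0,1) : \varphi(s) \geq \gamma\}$ contains a $(c/N)$-separated set of cardinality at least $N^{\kappa - o(1)}$. \end{lemma}

\begin{proof} We have $SS^{\ast} = PQP$, where $P$ and $Q$ are the orthogonal projections
\[ P := \Pi \otimes 1 \quad \text{and} \quad Q := \bigoplus_{x \in X_l}D_{\alpha'x}\Pi'D_{\alpha'x}^{\ast}. \]
Since $\|S\| \leq 1$ and $p \geq 2$,
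\[ \|S\|_{2p}^{2p} \leq \|S\|_4^4 = \tr(PQPQ) = v'\sum_{x,x' \in X_l}|\Pi(x,x')|^2\varphi(\alpha'(x - x')) = vv'\theta. \]
Here
\[ \theta := \sum_{|t| < a^l}\pi(t)\varphi(\alpha't) \quad \text{and} \quad \pi(t) := \frac1v\sum_{x - x' = t}|\Pi(x,x')|^2. \]
Note that $\pi$ is an even probability vector, so $\theta \leq 1$. Combining this computation with \eqref{counter} and \eqref{pigeon}, we find
\[ |Y_K|^2N^{2p\kappa - o(1)} \leq (\lambda^pv) \cdot ((\lambda')^pv') \cdot \theta. \]
By \eqref{upper}, each of the first two factors on the right is at most $|Y_K|N^{p\kappa + o(1)}$. So all three factors are within $N^{o(1)}$ of their upper bounds. This gives \eqref{dominant}, and also
\[ \theta \geq N^{-o(1)} \quad \text{and} \quad \lambda^pv \geq |Y_K|N^{p\kappa - o(1)}. \]
Since $v \leq |Y_K|$, it follows that $\lambda \geq N^{\kappa - o(1)}$.

Next, $\Pi \leq \lambda^{-1}H$, so $\Pi(x,x) \leq N^{-\kappa + o(1)}$ for all $x$ by \eqref{diagonal}. Using $|\Pi(x,x')|^2 \leq \Pi(x,x)\Pi(x',x')$ and $\sum_x\Pi(x,x) = v$, we deduce that
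\[ \pi(t) \leq N^{-\kappa + o(1)}, \qquad t \in \Z. \]
Put $\gamma := \theta/2$. The integers $t$ with $\varphi(\alpha't) \geq \gamma$ have total $\pi$-mass at least $\gamma$. As $\pi$ and $\varphi$ are even, at least $N^{\kappa - o(1)}$ of them lie in $[0,a^l)$. By \eqref{separation}, the corresponding points $\alpha't$ are $(c/N)$-separated modulo $1$. \end{proof}

\subsection{Applying Shmerkin's inverse theorem}

Let $n := \lfloor m^{-1}\log N \rfloor$ and $\Delta := 2^{-mn}$, so that $\Delta \sim_m 1/N$. The next lemma uses the pigeonholing of symmetry sets familiar from the asymmetric Balog--Szemer\'edi--Gowers theorem, see \cite[Section 2.6]{TV}.

\begin{lemma}\label{structure} For large $K$, there is a finite set $V \subset [0,1)$ on which $\varphi \geq N^{-o(1)}$, and which has an $(m,n)$-uniform translate $V + z_0$ with $|\calS_{\epsilon}(V + z_0)| \geq \kappa n/2$. \end{lemma}

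\begin{proof} Let $\gamma_0 := \gamma$ and $\gamma_{i+1} := \gamma_i^2/2$. Let $E_i \subset \Delta\Z \cap [0,1)$ consist of those $z$ for which $[z,z + \Delta)$ contains a point $s$ with $\varphi(s) \geq \gamma_i$. The sets $E_i$ increase with $i$, and Lemma \ref{symmetries} gives
\[ N^{\kappa - o(1)} \leq |E_i| \leq \Delta^{-1}. \]
Hence there is an index $0 \leq i < \lceil 2/\vartheta \rceil$ such that
\begin{equation}\label{doubling} |E_{i+1}| \leq \Delta^{-\vartheta/2}|E_i|. \end{equation}
Since $i$ is bounded, $\gamma_{i+1} \geq N^{-o(1)}$. For each $z \in E_i$, fix $s(z) \in [z,z + \Delta)$ with $\varphi(s(z)) \geq \gamma_i$.

Let $z_1,z_2$ be independent and uniformly distributed in $E_i$, and write $s_j := s(z_j)$. Let $(c_h)_{h \in \Z}$ be the Fourier coefficients of $\varphi$. They form a probability vector, so by Cauchy--Schwarz
\[ \E\,\varphi(s_1 - s_2) = \sum_hc_h|\E\,e(hs_1)|^2 \geq \Big|\sum_hc_h\,\E\,e(hs_1)\Big|^2 = (\E\,\varphi(s_1))^2 \geq \gamma_i^2. \]
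Consequently $\varphi(s_1 - s_2) \geq \gamma_{i+1}$ with probability at least $\gamma_{i+1}$. When this happens, $z_1 - z_2$ is within $2\Delta$ of $E_{i+1} + \{-1,0\}$, which leaves it $\lesssim |E_{i+1}|$ possible values.

Let $\eta_1$ be the law of $z_1$, and let $\eta_2$ be the law of $1 - \Delta - z_2$. By Cauchy--Schwarz and \eqref{doubling},
\[ \|\eta_1 \ast \eta_2\|_{\ell^2} \gtrsim \gamma_{i+1}|E_{i+1}|^{-1/2} \geq \gamma_{i+1}\Delta^{\vartheta/4}\|\eta_1\|_{\ell^2}. \]
For large $K$, the hypothesis of Theorem \ref{shmerkin} is therefore met. We obtain $U \subset E_i$ and $z_0 \in \Delta\Z$ such that $U + z_0$ is $(m,n)$-uniform and
\[ m|\calS_{\epsilon}(U + z_0)| \geq \log|E_i| - \epsilon mn \geq (\kappa - \epsilon - o(1))mn \geq \kappa mn/2. \]
Take $V := \{s(z) : z \in U\}$. The sets $V + z_0$ and $U + z_0$ meet the same dyadic intervals of length $\Delta$, so they have the same branching numbers. \end{proof}

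\subsection{The contradiction}

Let $\nu$ be the uniform probability measure on the set $V$ of Lemma \ref{structure}. We estimate $\Phi_K(\mu_{\alpha'} \ast \nu)$ in two ways. Since $G \geq \lambda'\Pi'$,
\[ \tr\big(\Pi'G_K(\mu_{\alpha'} \ast \nu)\big) = \int \tr(\Pi'D_sGD_s^{\ast})\,d\nu(s) \geq \lambda'v'\int\varphi\,d\nu \geq \lambda'v'N^{-o(1)}. \]
By H\"older's inequality for Schatten norms, the left side is at most
\[ (v')^{1 - 1/p}\|G_K(\mu_{\alpha'} \ast \nu)\|_p. \]
Together with \eqref{dominant}, this gives
\begin{equation}\label{lower} \Phi_K(\mu_{\alpha'} \ast \nu) \geq N^{\kappa - o(1)}. \end{equation}
On the other hand, $\Phi_K$ is translation invariant, so Proposition \ref{flattening} applies to $\nu$. Recalling that $\epsilon = \kappa^2/8$ and $\kappa \leq 1$, we get
\[ \Phi_K(\mu_{\alpha'} \ast \nu) \lesssim_m 2^{(\kappa + \epsilon - (\kappa - \epsilon)\kappa/2)mn} \leq N^{\kappa - \kappa^2/4}. \]
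This contradicts \eqref{lower} for large $K$, and proves Proposition \ref{mainProp}.

\section{Proof of Proposition \ref{flattening}}\label{s:flattening}

We first match the dyadic scales of $V$ with the $b$-adic scales of $Y_K$. Put
\[ k_s := \lfloor ms/\log b \rfloor \quad (0 \leq s \leq n), \qquad j_s := k_{s+1} - k_s \quad (0 \leq s < n). \]
Then $b^{-1} < b^{k_s}2^{-ms} \leq 1$ and $b^{j_s} \sim 2^m$. Also $0 \leq K - k_n \lesssim m$.

Let $I$ be a dyadic interval of length $2^{-ms}$ which meets $V$, and let $z_I$ be its left endpoint. Let $\nu^I$ be the law of $b^{k_s}(z - z_I)$, where $z$ is uniformly distributed in $V \cap I$. This is a probability measure on $[0,1]$. Define
\[ P_s := \sup_{\alpha,I}\Phi_{k_n - k_s}(\mu_{\alpha} \ast \nu^I) \quad (s \leq n), \qquad Q_s := \sup_{\alpha,I}\Phi_{j_s}(\mu_{\alpha} \ast \nu^I) \quad (s < n), \]
where $\alpha \in \calO$, and $I$ ranges over the dyadic intervals of length $2^{-ms}$ meeting $V$. Note that $P_n = 1$.

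We claim that there is a constant $C_1$, independent of $m$, such that
\begin{equation}\label{recursion} P_s \leq C_1Q_sP_{s+1}, \qquad 0 \leq s < n. \end{equation}
Let $J$ range over the $R_s$ dyadic subintervals of $I$ of length $2^{-m(s+1)}$ which meet $V$. By uniformity, they contain equally many points of $V$. So $\nu^I$ has a $(j_s,1)$-decomposition with weights $1/R_s$, base points $b^{k_s}(z_J - z_I)$ and pieces $\nu^J$. By \eqref{selfsim} and \eqref{rotation}, $\mu_{\alpha}$ has a $(j_s,\sup\calO)$-decomposition whose pieces all equal $\mu_{\calR^{j_s}\alpha}$. Convolving the two decompositions, we obtain a $(j_s,1 + \sup\calO)$-decomposition of $\mu_{\alpha} \ast \nu^I$ with pieces $\mu_{\calR^{j_s}\alpha} \ast \nu^J$. Since $\calR^{j_s}\alpha \in \calO$, the claim follows from \eqref{sub}.

We next estimate $Q_s$. For every $s$, \eqref{basic} and \eqref{kappa} give $Q_s \leq \Psi_{j_s} \leq 2^{\kappa m + o(m)}$. Thus, if $m_0$ is large enough,
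\begin{equation}\label{allScales} C_1Q_s \leq 2^{(\kappa + \epsilon)m}, \qquad 0 \leq s < n. \end{equation}
Now let $s \in \calS_{\epsilon}(V)$. After the rescaling which defines $\nu^I$, the intervals $J$ are disjoint, have length $\sim b^{-j_s}$, and have mass $1/R_s \lesssim 2^{\epsilon m}b^{-j_s}$. By \eqref{basic} and Lemma \ref{flat},
\[ \Phi_{j_s}(\mu_{\alpha} \ast \nu^I) \leq \Phi_{j_s}(\nu^I) \lesssim 2^{\epsilon m}. \]
Increasing $m_0$ if necessary, we have
\begin{equation}\label{fullScales} C_1Q_s \leq 2^{2\epsilon m}, \qquad s \in \calS_{\epsilon}(V). \end{equation}
Multiplying the inequalities \eqref{recursion}, and inserting \eqref{allScales} and \eqref{fullScales}, we arrive at
\[ P_0 \leq 2^{(\kappa + \epsilon)mn - (\kappa - \epsilon)m|\calS_{\epsilon}(V)|}. \]

Finally, $\nu$ is a convex combination of translates of the measures $\nu^I$ with $I$ of length $1$. Hence $\Phi_{k_n}(\mu_{\alpha} \ast \nu) \leq P_0$. Decompose $\mu_{\alpha} \ast \nu$ along the $b$-adic intervals of length $b^{-k_n}$. Then \eqref{sub} and \eqref{basic} give
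\[ \Phi_K(\mu_{\alpha} \ast \nu) \lesssim |Y_{K - k_n}|\,\Phi_{k_n}(\mu_{\alpha} \ast \nu) \lesssim_m P_0. \]
This proves Proposition \ref{flattening}. \qed

\end{document}
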